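\documentclass[11pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}[1]{\lVert #1\rVert}
\newcommand{\grow}{{\tt Grow}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Efficient Partitioning Oracles for Hyperfinite Graphs,\\ without the Square-Root Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A partitioning oracle gives local access to a partition of a graph into small parts with few edges between them. Hassidim, Kelner, Nguyen, and Onak (FOCS 2009) built such oracles for all hyperfinite graphs, at a cost per query that is at least exponential in the part size $k$. Polynomial cost was later achieved for bounded-treewidth graphs and for minor-free graphs.

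We construct oracles that need no structural assumption. Suppose that a bounded-degree graph can be split into parts of size $k\ge1/\eps$ by removing an $\eps$ fraction of its edges. Our first oracle runs in time $\poly(k)$ and removes an $\eps\polylog(k)$ fraction. The second runs in time quasi-polynomial in $k$ and removes an $O(\eps\log(1/\eps))$ fraction.

Both are based on a local growth process driven by minimum cuts instead of random walks. The process also removes the square-root loss from local graph partitioning. Started at a typical vertex of any set of volume $k$ and conductance $\phi$, in any graph, it finds in time $\poly(k)$ a set of volume $\poly(k)$ and conductance $O(\phi)$. Earlier local algorithms guarantee only $O(\sqrt\phi)$, or require further assumptions.
\end{abstract}

\section{Introduction}

Many constant-time graph algorithms follow one plan. They cut the input into small parts, sample a few parts, and solve the problem on each of them. The plan requires that a good partition exist, and that the part containing a given vertex can be found quickly. The second requirement has been met efficiently for particular graph families. We show that it essentially follows from the first.

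\paragraph{Hyperfinite Graphs.}
For a set $S$ of vertices, let $\vol(S)$ be the sum of their degrees and let $\partial S$ be the set of edges leaving $S$. The \emph{conductance} of $S$ is $\phi(S)=|\partial S|/\vol(S)$. An $n$-vertex graph of maximum degree at most $d$ is \emph{$(\eps,k)$-hyperfinite} if its vertices can be partitioned into sets of volume at most $k$ with at most $\eps dn$ edges between different sets. Measuring parts by volume instead of cardinality changes $k$ by a factor of at most $d$. A family is \emph{hyperfinite} if for every $\eps>0$ a single $k$ works for all its members.

\paragraph{The Query Model.}
As in \cite{GR}, an algorithm may ask for the degree of a vertex and for its $j$-th neighbor, at unit cost. We assume a degree bound only when we speak of hyperfinite graphs.

\paragraph{Partitioning Oracles.}
A \emph{partitioning oracle} \cite{HKNO} is a randomized procedure that takes a vertex and returns its part in a partition of the input graph. The partition must be determined by the graph and the random bits, regardless of which vertices are queried. An edge is \emph{cut} if its ends lie in different parts. Running times are per query, and omit the logarithmic overhead of storing the random bits used so far.

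Hassidim {\it et al.}~\cite{HKNO} gave an oracle for every hyperfinite family (see also \cite{Onak}). Its cost is at least exponential in $k$, and they asked for polynomial cost in the minor-free case. Edelman, Hassidim, Nguyen, and Onak~\cite{EHNO} achieved this for bounded treewidth. For minor-free graphs, Levi and Ron~\cite{LR} obtained a quasi-polynomial bound and Kumar, Seshadhri, and Stolman~\cite{KSS} a polynomial one. Kumar, Lahiri, and Seshadhri~\cite{KLS} recently reduced the randomness needed in that setting. For general hyperfinite graphs we know of no bound subexponential in $k$.

The oracle of \cite{KSS} is based on random walks. It could plausibly be adapted to other families with $k=\poly(1/\eps)$, but random walks incur the square-root loss of Cheeger's inequality. This loss is familiar from \emph{local graph partitioning}, where one is given a random vertex of an unknown set of conductance $\phi$ and volume $k$, and must find a small set of low conductance without reading the whole graph. Following Spielman and Teng~\cite{ST}, Andersen, Chung, and Lang~\cite{ACL} obtained conductance $O(\sqrt{\phi\log k})$. Oveis Gharan and Trevisan~\cite{OT} and Kwok and Lau~\cite{KL} obtained $O(\sqrt{\phi/\gamma})$ with volume $O(k^{1+\gamma})$; see also \cite{ABS}. Better bounds are known under extra assumptions, for instance that the unknown set is well connected inside, or that a large piece of it is given \cite{ZLM,OZ,WFHMR,FWY}.

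\paragraph{Our Main Results.}
Throughout, $k\ge16$ and $1/\eps$ are integers with $8\le 1/\eps\le k$, and both are given to the algorithms. Hidden constants are absolute. Our first oracle competes with every small set of every graph.

\begin{theorem}\label{thm:poly}
For every $\gamma\in(0,1]$ there is a partitioning oracle with the following properties on every graph.
\begin{enumerate}
\item It answers each query in time $k^{O(1/\gamma)}$.
\item Each part is a single vertex or has volume $k^{O(1/\gamma)}$.
\item For every set $S$ with $\vol(S)\le k$, the expected number of cut edges with an end in $S$ is
\[
O\bigl(\gamma^{-1}(\log k)^{1+\gamma}\log(1/\eps)\bigr)\cdot\bigl(|\partial S|+\eps\vol(S)\bigr).
\]
\end{enumerate}
In particular, on an $(\eps,k)$-hyperfinite graph it cuts $O(\gamma^{-1}\eps(\log k)^{1+\gamma}\log(1/\eps))\,dn$ edges in expectation.
\end{theorem}

The last claim follows by summing Claim 3 over the sets of a good partition. It says nothing if $k$ is exponential in $1/\eps$. Our second oracle covers that case too, and hence every hyperfinite family.

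\begin{theorem}\label{thm:quasi}
There is a partitioning oracle that answers each query in time $\exp(O(\log^5k))$, and whose parts are single vertices or have volume $k^{O(\log\log k)}$. On every $(\eps,k)$-hyperfinite graph it cuts $O(\eps\log(1/\eps))\,dn$ edges in expectation.
\end{theorem}

The process behind both oracles finds sparse cuts up to a constant factor.

\begin{theorem}\label{thm:local}
There is a deterministic algorithm that, given a vertex $v$ of degree at most $k$, runs in time $k^{O(1)}$ and returns a nonempty set of volume at most $128k^4/\eps$. It has the following guarantee. Let $S$ be a set with $\vol(S)\le k$ and $\phi(S)\le\eps$, and let $\eta\in(0,1)$. The vertices $v\in S$ for which the returned set has conductance greater than $40\eps/\eta$ have total volume less than $\eta\vol(S)$.
\end{theorem}

To our knowledge, this is the first algorithm running in time polynomial in $k$ that avoids the square-root loss from a single starting vertex with no assumption on $S$. The price is that time and volume are polynomial in $k$, whereas in \cite{ACL,OT} the dependence on $k$ is almost linear.

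\paragraph{Applications.}
Let $\delta>0$ denote the desired accuracy.
\begin{itemize}
\item {\bf All families with strongly sublinear separators.} Suppose that for some fixed $\alpha>0$, every $N$-vertex induced subgraph of the input has a balanced separator of size $O(N^{1-\alpha})$. Recursive separation \cite{LT} shows that the input is $(\eps,d\poly(1/\eps))$-hyperfinite for all $\eps$. With $\eps=\delta/\polylog(d/\delta)$, Theorem~\ref{thm:poly} gives an oracle that runs in time $\poly(d/\delta)$ and cuts at most $\delta dn$ edges with probability $9/10$. This recovers the polynomial bounds of \cite{EHNO,KSS}. It also covers, for example, subgraphs of grids of any fixed dimension, and graphs drawn with boundedly many crossings per edge. More generally, the loss in Theorem~\ref{thm:poly} is harmless whenever $k\le\exp(\eps^{-\alpha})$ for a fixed $\alpha<1$.

\item {\bf Testing and approximation.} Consider a property that is closed under induced subgraphs and disjoint unions, and whose members have separators as above. By the reductions of \cite{HKNO}, it is testable with $\poly(d/\delta)$ queries in the bounded-degree model. On such graphs, the sizes of a minimum vertex cover and a minimum dominating set can be estimated within $\delta n$ with $\poly(d/\delta)$ queries. For an arbitrary hyperfinite family, Theorem~\ref{thm:quasi} makes these query bounds quasi-polynomial in the part size.

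\item {\bf Estimating hyperfiniteness.} Let $d\le k$, and let $\mathrm{opt}$ be the least number of edges cut by a partition into sets of volume at most $k$. Splitting each part of our oracles optimally into such sets needs no further queries and cuts at most $\mathrm{opt}$ further edges. Sampling from the resulting partition estimates $\mathrm{opt}$ within a factor $\polylog(k)$ and an additive error $\eps\polylog(k)\,dn$, using $\poly(k)$ queries.
\end{itemize}

\subsection{Overview of Our Techniques}

We grow a set around a vertex $v$. In each step we make its boundary edges slightly more expensive, and then enlarge the set to the cheapest cut that contains it. The boundary moves quickly along narrow passages and slowly where the graph expands, so the volume grows at most exponentially with time. This is a discrete version of the weak inverse mean curvature flow of Huisken and Ilmanen~\cite{HI}. Computing each cut locally is standard \cite{OZ}, and repeated flow computations from a single vertex also appear in \cite{WFHMR}.

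Let $u_v(x)$ be the time at which the set reaches $x$. Our key observation is that the total variation of $u_v$ inside \emph{any} set is bounded in terms of the boundary of that set. We call such functions \emph{tame}. The corresponding inequality for the logarithm of a random-walk potential bounds a sum of squares, which is the source of the square root.

For Theorem~\ref{thm:local}, we share the unknown set among its vertices $v$ in proportion to $e^{-u_v/3}$, as in exponential-shift clustering \cite{MPX}. The variation of the shares is bounded by that of the functions $u_v$. Tameness gives a bound in the opposite direction, and the two constants multiply to less than one.

An oracle needs more, because a vertex must be able to find every set that claims it. We show that any small set can be cheaply divided into \emph{cells} on which all tame functions have small range. The vertices of a cell therefore all reach one another. The cells are a variant of the boundary-linked clusters of \cite{Racke,GRST}, with an expansion rate that depends on the scale, in the spirit of \cite{Seymour}. They appear only in the analysis. Finally, each vertex proposes minimum cuts among the vertices that it reaches and that reach it. We accept proposals in random order, as in \cite{CKR,EHNO}, or in rounds, as in parallel set cover \cite{BRS}.

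\paragraph{Note:} We have not optimized the exponents. We do not know whether the running time of Theorem~\ref{thm:poly} and the guarantee of Theorem~\ref{thm:quasi} can be achieved together.

\section{Definitions}

Isolated vertices form their own parts, so we assume that $G=(V,E)$ has none. We write $L=\ln k$. Let $E[A]$ be the set of edges with both ends in $A$, and let $e(A,B)$ be the number of edges between disjoint sets $A$ and $B$. The \emph{cost} of $A$ is
\[
\cost{A}=|\partial A|+2\eps\vol(A).
\]
For $f:V\to\mathbb R$ and an edge $e=xy$, let $|\nabla f(e)|=|f(x)-f(y)|$.

\begin{definition}
A function $u:V\to\mathbb R$ is \emph{tame} if for every $T\subseteq V$,
\[
\sum_{e\in E[T]}\bigl(\exp|\nabla u(e)|-1\bigr)\le\tfrac98\cost{T}.
\]
\end{definition}

If $u$ is tame, then so is $-u$. For nonnegative edge weights $c$ and any real $\psi$, the function $f(A)=c(\partial A)+\psi\vol(A)$ is \emph{submodular}:
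\[
f(A\cup B)+f(A\cap B)\le f(A)+f(B).
\]
Among the subsets of a given set $D$, it therefore has a unique largest minimizer. This minimizer is found by one minimum cut computation on the edges incident to $D$.

\section{Cells in Sets with Small Boundary}

This section proves the structural fact on which both oracles rest.

\begin{lemma}\label{lem:cells}
Let $\vol(S)\le k$, let $\theta\in(0,1]$, and put $R_\theta=400(L+\theta^{-1}\ln L)$. There is a partition $\mathcal C$ of $S$ into \emph{cells} with the following properties.
\begin{enumerate}
\item $\sum_{C\in\mathcal C}\cost C\le k^{2\theta}\cost S$.
\item For every cell $C$ and every tame $u$, we have $\max_Cu-\min_Cu<R_\theta$.
\end{enumerate}
\end{lemma}

\subsection{A Partition into Well-Linked Cells}

Choose a partition $\mathcal C$ of $S$ into nonempty sets that minimizes $\sum_C\cost C^{1+\theta}$. Comparison with the partition $\{S\}$ gives
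\begin{equation}\label{eq:potential}
\sum_{C\in\mathcal C}\cost C^{1+\theta}\le\cost S^{1+\theta}.
\end{equation}
In particular, $\cost C\le\cost S\le 5k/4$ for every cell. Every cell induces a connected graph, because splitting off a component would decrease the sum.

Fix a cell $C$ and let $M=\cost C$. For $A\subseteq C$ put
\[
\mu(A)=e(A,V\setminus C)+2\eps\vol(A).
\]
Then $\mu$ is additive, $\mu(C)=M$, and $\cost A=\mu(A)+e(A,C\setminus A)$. Define
\[
h(\beta)=\frac{\beta}{20}\min\Bigl\{1,\ \theta\ln\frac{eM}{\beta}\Bigr\},\qquad 0<\beta\le M.
\]
As a minimum of two increasing functions, $h$ is increasing.

\begin{lemma}\label{lem:linked}
If $A\subseteq C$ is nonempty and $\mu(A)\le M/2$, then $e(A,C\setminus A)\ge h(\mu(A))$.
\end{lemma}

\begin{proof}
Let $\beta=\mu(A)$ and $c=e(A,C\setminus A)$. We may assume that $c<\beta/20$. Splitting $C$ into $A$ and $C\setminus A$ does not decrease the sum, so
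\[
M^{1+\theta}\le(\beta+c)^{1+\theta}+(M-\beta+c)^{1+\theta}.
\]
Divide by $M^\theta$ and use $M-\beta+c\le M$. With $q=((\beta+c)/M)^\theta$ we get $\beta-c\le(\beta+c)q$, that is, $2c\ge(\beta+c)(1-q)$.

Let $y=\ln(eM/\beta)\ge\ln(2e)$. Then $(\beta+c)/M\le\frac{21}{20}e^{1-y}\le e^{-y/3}$. Hence $1-q\ge1-e^{-\theta y/3}\ge\frac14\min\{1,\theta y\}$, and $c\ge\frac\beta8\min\{1,\theta y\}\ge h(\beta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cells}}

\begin{proof}
Every cell has cost at least $2\eps$, and $\cost S/(2\eps)\le k^2$. So \eqref{eq:potential} gives
\[
\sum_C\cost C\le(2\eps)^{-\theta}\cost S^{1+\theta}\le k^{2\theta}\cost S,
\]
which is Claim 1.

For Claim 2, fix a cell $C$ and a tame $u$. Let $m$ be a median of $u$ on $C$, so that each of $C\cap\{u<m\}$ and $C\cap\{u>m\}$ has $\mu$-measure at most $M/2$. Let $t_0=\min_Cu$. Since $-u$ is also tame, it suffices to show that $m-t_0<R_\theta/2$. We may assume that $m-t_0>1$.

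For $t\in[t_0,m)$, let $T_t=C\cap\{u\le t\}$ and $p(t)=e(T_t,C\setminus T_t)$. Connectivity and Lemma~\ref{lem:linked} give
\[
p(t)\ge\max\{1,h(\mu(T_t))\}.
\]
Write each edge of $E[C]$ as $xy$ with $u(x)\le u(y)$, and define
\[
I(t)=\sum_{xy:\ u(x)\le t}\bigl(e^{\min\{u(y),t\}-u(x)}-1\bigr),\qquad
P(t)=\sum_{xy:\ u(x)\le t<u(y)}e^{t-u(x)}.
\]
The function $I$ is continuous and piecewise smooth, $I(t_0)=0$, and $I'=P\ge p$. Tameness for $C$ gives $I(t)\le2M$. The edges between $T_t$ and $C\setminus T_t$ contribute at most $P(t)$ to $I(t)$, so tameness for $T_t$ gives
\[
I(t)\le2\cost{T_t}+P(t)\le3P(t)+2\mu(T_t).
\]
Therefore $P(t)\ge I(t)/6$ or $\mu(T_t)\ge I(t)/4$. In both cases, for $t>t_0$,
\[
I'(t)=P(t)\ge h(I(t)/4).
\]

Put $z(t)=\ln(4eM/I(t))$. Then $z>1$, and the last inequality reads $z'\le-\frac1{80}\min\{1,\theta z\}$. Since $I'\ge1$, we have $I(t_0+1)\ge1$, so $z(t_0+1)\le\ln(5ek)\le2L$. It follows that
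\[
m-t_0\le1+80\int_1^{2L}\Bigl(1+\frac1{\theta z}\Bigr)dz\le1+160\bigl(L+\theta^{-1}\ln L\bigr)<R_\theta/2.\qedhere
\]
\end{proof}

\section{Growing a Region around a Vertex}

We now compute tame functions locally. We then use them to find sparse cuts and to find supersets of cells.

\subsection{Computing a Tame Function}

\medskip\noindent{\bf Procedure \grow$(v,N)$}, for a vertex $v$ and an integer $N\ge2$.
\begin{enumerate}
\item Let $J$ be the least integer with $(1+\eps)^J\ge N$. Let $A_{-1}=\{v\}$, and give every edge weight $c_0(e)=1$.
\item For $j=0,1,\dots,J-1$:
\begin{enumerate}
\item If $j\ge1$, obtain $c_j$ from $c_{j-1}$ by multiplying the weight of every edge in $\partial A_{j-1}$ by $1+\eps$.
\item Let $A_j$ be the smallest minimizer of $F_j(A)=c_j(\partial A)+\eps\vol(A)$ over all $A\supseteq A_{j-1}$.
\end{enumerate}
\item Return $B_v=A_{J-1}$.
\end{enumerate}
For $x\in B_v$, let $\ell(x)$ be the least $j\ge0$ with $x\in A_j$. For $x\notin B_v$, let $\ell(x)=J$. Define $u_v(x)=\ell(x)\ln(1+\eps)$. Thus $u_v(v)=0$, and $u_v\ge\ln N$ outside $B_v$.

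\begin{lemma}\label{lem:grow}
The function $u_v$ is tame, and $\vol(B_v)\le2N\deg(v)/\eps$. The procedure runs in time polynomial in $N\deg(v)/\eps$.
\end{lemma}

\begin{proof}
\emph{Volume.} We have $F_0(A_{-1})=(1+\eps)\deg(v)$ and, for $j\ge1$, $F_j(A_{j-1})\le(1+\eps)F_{j-1}(A_{j-1})$. Hence for all $j<J$,
\begin{equation}\label{eq:volume}
\eps\vol(A_j)\le F_j(A_j)\le F_j(A_{j-1})\le(1+\eps)^{j+1}\deg(v)\le2N\deg(v).
\end{equation}

\emph{Time.} Step 2(b) is a minimum cut problem. Contract $A_{j-1}$ to a source, use the capacities $c_j$, and join every other vertex $x$ to a sink by an arc of capacity $\eps\deg(x)$. Call $x$ \emph{saturated} if this arc is full. Augment along shortest paths, found by a breadth-first search that stops at the first unsaturated vertex. Only $A_{j-1}$ and the saturated vertices have their neighbors read, and saturated vertices stay saturated. By \eqref{eq:volume}, the flow value is at most $2N\deg(v)$, so their total volume is at most $2N\deg(v)/\eps$. This is a run of the Edmonds--Karp algorithm on a network of polynomial size, with capacities of polynomial bit length. At the end, $A_j$ is the set reachable from the source in the residual network. There are $J=O(\eps^{-1}\log N)$ such computations.

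\emph{Tameness.} Fix $T\subseteq V$ and let
\[
\sigma_j=F_j(A_j\cup T)-F_j(A_j).
\]
The choice of $A_j$ gives $\sigma_j\ge0$. Also, $\sigma_0\le F_0(T)=|\partial T|+\eps\vol(T)$. For $1\le j<J$, let $\Delta_j$ be the total increase, in step $j$, of the weights of the edges from $A_{j-1}$ to $T\setminus A_j$. We claim that
\begin{equation}\label{eq:slack}
\sigma_j\le\sigma_{j-1}-\Delta_j.
\end{equation}
Let $X=A_{j-1}\cup T$ and $Y=X\cap A_j$. Since $X\cup A_j=A_j\cup T$, submodularity gives $\sigma_j\le F_j(X)-F_j(Y)$. Both $X$ and $Y$ contain $A_{j-1}$, and $X\setminus Y=T\setminus A_j$. So among the edges raised in step $j$, those in $\partial Y$ are those in $\partial X$ together with those that enter $T\setminus A_j$. Therefore
\[
F_j(X)-F_j(Y)=F_{j-1}(X)-F_{j-1}(Y)-\Delta_j.
\]
Finally, $F_{j-1}(Y)\ge F_{j-1}(A_{j-1})$ by the choice of $A_{j-1}$. This proves \eqref{eq:slack}, and hence
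\[
\sum_j\Delta_j\le|\partial T|+\eps\vol(T).
\]

Consider an edge $e=xy\in E[T]$ with $r=\ell(y)-\ell(x)\ge1$. Its weight is raised for the first time in step $\ell(x)+1$, and its raises in steps $\ell(x)+1,\dots,\ell(y)-1$ are all counted in $\sum_j\Delta_j$. Together they amount to $(1+\eps)^{r-1}-1$. Moreover,
\[
\exp|\nabla u_v(e)|-1=(1+\eps)\bigl((1+\eps)^{r-1}-1\bigr)+\eps.
\]
Edges with $r=0$ contribute nothing, and $|E[T]|\le\vol(T)$. Summing over $E[T]$ gives at most
\[
(1+\eps)\bigl(|\partial T|+\eps\vol(T)\bigr)+\eps\vol(T)\le\tfrac98\cost T.\qedhere
\]
\end{proof}

\subsection{Finding a Sparse Cut (Proof of Theorem~\ref{thm:local})}

\begin{proof}
The algorithm runs \grow$(v,(4k)^3)$ and returns a nonempty subset of $B_v$ of minimum conductance. Such a subset is found in polynomial time by minimizing $|\partial A|-\psi\vol(A)$ over $A\subseteq B_v$ and searching over $\psi$, as in \cite{LangRao}. Lemma~\ref{lem:grow} gives the bounds on time and volume.

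Let $W$ be the set of $v\in S$ such that no nonempty subset of $B_v\cap S$ has conductance at most $40\eps/\eta$. Suppose for a contradiction that $\vol(W)\ge\eta\vol(S)$. For $v\in W$ and $x\in S$, define
\[
Z(x)=1+\sum_{v'\in W}e^{-u_{v'}(x)/3},\qquad w_v(x)=\frac{e^{-u_v(x)/3}}{Z(x)}.
\]
Set $w_v=0$ outside $S$. For an edge $e=xy$, write $\rho_v(e)=\exp|\nabla u_v(e)|$ and $m_v(e)=\min\{w_v(x),w_v(y)\}$. We compare the two sums
\[
X=\sum_{v\in W}\sum_{e\in E[S]}m_v(e)(\rho_v(e)-1),\qquad Y=\sum_{v\in W}\sum_{e\in E[S]}|\nabla w_v(e)|.
\]

First we show that $Y\le\frac23X$. Let $e=xy\in E[S]$ with $Z(x)\le Z(y)$. If $w_v(y)>w_v(x)$, then
\[
w_v(y)-w_v(x)\le m_v(e)\bigl(\rho_v(e)^{1/3}-1\bigr)\le\tfrac13m_v(e)(\rho_v(e)-1).
\]
Also, $\sum_vw_v(y)=1-1/Z(y)\ge\sum_vw_v(x)$. So the decreases from $x$ to $y$ add up to no more than the increases, and $\sum_v|\nabla w_v(e)|\le\fr23\sum_vm_v(e)(\rho_v(e)-1)$.

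Next, apply the tameness of $u_v$ to $T=\{w_v>t\}$ and integrate over $t>0$:
\[
\sum_{e\in E[S]}m_v(e)(\rho_v(e)-1)\le\frac98\Bigl(\sum_{e\in E}|\nabla w_v(e)|+2\eps\sum_x\deg(x)w_v(x)\Bigr).
\]
Sum over $v$, and use $\sum_vw_v\le1$ and $|\partial S|\le\eps\vol(S)$. We obtain
\[
X\le\tfrac98\bigl(Y+3\eps\vol(S)\bigr)\le\tfrac34X+\tfrac{27}8\eps\vol(S).
\]
Thus $X\le\frac{27}2\eps\vol(S)$ and $Y\le9\eps\vol(S)$. Adding the edges of $\partial S$ gives
\begin{equation}\label{eq:gradient}
\sum_{v\in W}\sum_{e\in E}|\nabla w_v(e)|\le10\eps\vol(S).
\end{equation}

Let $\tau=1/(4k)$. Outside $B_v$ we have $w_v\le\tau$, so for $t\ge\tau$ the set $T_{v,t}=\{w_v>t\}$ is contained in $B_v\cap S$. For $x\in W$ we have $Z(x)\ge2$, because $u_x(x)=0$, and so $\sum_vw_v(x)\ge1/2$. Consequently,
\[
\sum_{v\in W}\int_\tau^1\vol(T_{v,t})\,dt\ge\frac{\vol(W)}2-|W|\,\tau\vol(S)\ge\frac{\vol(W)}4.
\]
The same expression with $|\partial T_{v,t}|$ in place of $\vol(T_{v,t})$ is at most $10\eps\vol(S)$, by \eqref{eq:gradient}. So some nonempty $T_{v,t}$ with $v\in W$ and $t\ge\tau$ has conductance at most $40\eps\vol(S)/\vol(W)\le40\eps/\eta$. This contradicts the definition of $W$.
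\end{proof}

\subsection{Symmetric Neighborhoods That Contain the Cells}

Fix $\theta\in(0,1]$, and let $N=\lceil e^{R_\theta}\rceil$ and $K=2Nk^2$. If $\deg(v)\le k$, let $B_v$ be the output of \grow$(v,N)$. Otherwise let $B_v=\{v\}$. Define
\[
D(v)=\{x\in B_v:\ v\in B_x\}.
\]

\begin{corollary}\label{cor:nbhd}
The sets $D(v)$ have the following properties.
\begin{enumerate}
\item $v\in D(v)$, and $x\in D(v)$ if and only if $v\in D(x)$.
\item If $\deg(v)>k$, then $D(v)=\{v\}$. Otherwise $\vol(D(v))\le K$. In both cases $D(v)$ can be computed in time $K^{O(1)}$.
\item If $C$ is a cell given by Lemma~\ref{lem:cells} and $v\in C$, then $C\subseteq D(v)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Claim 1 holds by definition. Claim 2 follows from Lemma~\ref{lem:grow}, by computing $B_x$ for each $x\in B_v$. For Claim 3, let $v,x\in C$. Both have degree at most $k$. Since $u_v$ is tame and $u_v(v)=0$, Lemma~\ref{lem:cells} gives $u_v(x)<R_\theta\le\ln N$. Hence $x\in B_v$, and by symmetry $v\in B_x$.
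\end{proof}

\section{The Partitioning Oracles}

Both oracles produce parts that are contained in sets $D(v)$, which gives the stated bounds on their volume. A vertex of degree greater than $k$ is always a part by itself, and its neighbors are never read.

\subsection{The Polynomial Oracle (Proof of Theorem~\ref{thm:poly})}

\begin{proof}
Take $\theta=\gamma\ln L/(2L)$. Then $k^{2\theta}=L^\gamma$ and $R_\theta\le1200L/\gamma$, so $K=k^{O(1/\gamma)}$. Let $\psi_i=2^i\eps$ for $0\le i\le i^*$, where $i^*=O(\log(1/\eps))$ is the least index with $\psi_{i^*}>1$. Let $A_{v,i}$ be the largest minimizer of
\[
f_i(A)=|\partial A|-\psi_i\vol(A)\qquad\text{over }A\subseteq D(v).
\]
Adding a vertex to a set always decreases $f_{i^*}$, so $A_{v,i^*}=D(v)$.

\medskip\noindent{\bf Global partition.} Give each vertex $v$ an independent uniform rank $r_v\in(0,1)$. Order the pairs $(v,i)$ by $i$, and pairs with equal $i$ by $r_v$. Assign each vertex $x$ to the first pair with $x\in A_{v,i}$. The vertices assigned to the same pair form a part.

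\medskip\noindent{\bf Local simulation.} If $x\in A_{v,i}$, then $v\in D(x)$. So the pair assigned to $x$ can be found in time $K^{O(1)}$ by computing $A_{v,i}$ for all $v\in D(x)$ and all $i$. To list the part of $x$, we repeat this for each vertex of the winning set. The bits of the ranks are drawn when first needed and then stored. This proves Claims 1 and 2.

\medskip
For Claim 3, divide $S$ into cells by Lemma~\ref{lem:cells}, and fix a cell $C$. The \emph{phase} of an edge is the least $i$ such that some $A_{v,i}$ contains one of its ends. The phase does not depend on the ranks. We bound the expected number of cut edges of each phase in $E[C]$.

Fix $v\in C$. Put $T_0=C$ and $T_i=C\setminus A_{v,i-1}$ for $i\ge1$. Every edge of $E[C]$ of phase $i$ lies in $E[T_i]$. We claim that
\begin{equation}\label{eq:remainder}
|\partial T_i|+\psi_i\vol(T_i)\le3\cost C.
\end{equation}
This is clear for $i=0$. For $i\ge1$, write $A=A_{v,i-1}$. Since $C\subseteq D(v)$, we have $f_{i-1}(A)\le f_{i-1}(A\cup C)$. That is,
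\[
e(T_i,A)+\psi_{i-1}\vol(T_i)\le e\bigl(T_i,V\setminus(A\cup C)\bigr)\le|\partial C|.
\]
As $|\partial T_i|\le e(T_i,A)+|\partial C|$ and $\psi_i=2\psi_{i-1}$, inequality \eqref{eq:remainder} follows.

Call a set $U$ \emph{solid} if $f_i(U)\le f_i(X)$ for all $X\subseteq U$. Every $A_{v',i}$ is solid. If $U$ is solid and $X$ is arbitrary, then
\[
f_i(X\cup U)\le f_i(X)+f_i(U)-f_i(X\cap U)\le f_i(X).
\]
Applying this to one set after another shows that a union of solid sets is solid. For solid $U$, the inequality $f_i(U)\le f_i(U\setminus T_i)$ and \eqref{eq:remainder} give
\begin{equation}\label{eq:frontier}
e(U\cap T_i,V\setminus U)\le e(U\cap T_i,U\setminus T_i)+\psi_i\vol(U\cap T_i)\le3\cost C.
\end{equation}

For an edge $e\in E[C]$ of phase $i$, let $n_e$ be the number of vertices $v'$ such that $A_{v',i}$ contains at least one end of $e$. Let $n'_e$ be the number for which it contains exactly one end. Then $1\le n_e\le2K$, and $e$ is cut with probability $n'_e/n_e$.

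Fix an integer $s\ge0$, and let $E_{i,s}$ consist of these edges with $2^{s-1}<n_e\le2^s$. For the analysis only, select each vertex $v'$ independently with probability $p=2^{-s}$, and let $U$ be the union of the selected sets $A_{v',i}$. An edge $e\in E_{i,s}$ lies in $\partial U$ with probability at least
\[
n'_e\,p(1-p)^{n_e-1}\ge\frac{n'_e}{6n_e}.
\]
By \eqref{eq:frontier}, $\partial U$ always contains at most $3\cost C$ edges of $E_{i,s}$. Therefore $\sum_{e\in E_{i,s}}n'_e/n_e\le18\cost C$.

There are $O(\log(1/\eps)\log K)$ relevant pairs $(i,s)$. Adding the edges of $\partial C$, we find that the expected number of cut edges with an end in $C$ is $O(\gamma^{-1}L\log(1/\eps))\cost C$. Claim 3 follows, since $\sum_C\cost C\le L^\gamma\cost S$.
\end{proof}

\subsection{The Oracle for All Hyperfinite Graphs (Proof of Theorem~\ref{thm:quasi})}

\begin{proof}
Take $\theta=1/L$. Then $k^{2\theta}=e^2$ and $\log K=O(L\log L)$. Let $s^*=\lceil\log_2K\rceil$, and let $\tau=O(L)$ be an integer with $(s^*+1)(2/3)^\tau\le\eps$.

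\medskip\noindent{\bf Global partition.} We maintain a set $F$ of free vertices, initially $V$. We perform rounds $j=0,1,\dots,j^*-1$, where $j^*$ is the least integer with $(5/6)^{j^*}\le\eps$. Afterwards, each free vertex becomes a part by itself.

In round $j$, let $\psi=62\eps(6/5)^j$, and let $H$ be the subgraph induced by the vertices that are free at the start of the round. At any moment of the round, let $A_v$, for each $v\in V$, be the largest minimizer of
\[
|\partial_HA|-\psi\vol(A)\qquad\text{over }A\subseteq D(v)\cap F.
\]
Here $\partial_H$ is the boundary in $H$, while volumes are taken in $G$. The \emph{load} of $x$ is the number of $v$ with $x\in A_v$. For $s=s^*,s^*-1,\dots,0$, do the following.
\begin{enumerate}
\item Repeat $\tau$ times: activate each $v\in V$ independently with probability $2^{-s}$. Assign each vertex of $\bigcup_{v\text{ active}}A_v$ to the active $v$ of least label whose set contains it, and remove it from $F$. The vertices assigned to $v$ in this repetition form a part.
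\item Remove from $F$ every vertex of load greater than $2^{s-1}$, making it a part by itself.
\end{enumerate}

\noindent{\bf Local simulation.} Count each repetition in Step 1, and each execution of Step 2, as one operation. There are $O(j^*s^*\tau)$ operations. What happens to $x$ in an operation depends only on the sets $A_v$ and the random bits of the vertices $v\in D(x)$. These sets are determined by the earlier status of $K^{O(1)}$ vertices. Recursion therefore finds the part of $x$ in time
\[
K^{O(j^*s^*\tau)}=\exp\bigl(O(L^4\log^2L)\bigr)\le\exp\bigl(O(L^5)\bigr).
\]

It remains to count the cut edges when $G$ is $(\eps,k)$-hyperfinite. The sets $S$ of a witnessing partition satisfy $\sum_S\cost S\le4\eps dn$. Dividing each of them by Lemma~\ref{lem:cells} gives a partition of $V$ into cells with
\[
\sum_C|\partial C|\le4e^2\eps dn\le30\eps dn.
\]

Fix round $j$. Let $a_j$ and $a_{j+1}$ be the expected volumes of $F$ before and after it. Let $Y$ be the number of edges of $H$ whose ends are separated during the round.

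As $F$ shrinks within the round, so does each $A_v$. Indeed, let $A$ be the old minimizer and $A'$ the new one. The set $A\cap A'$ is no better than $A'$, so by submodularity $A\cup A'$ is at least as good as $A$, and hence $A'\subseteq A$. Loads therefore never increase. They are at most $K$ initially, so they are at most $2^s$ throughout stage $s$.

A vertex removed in Step 2 had load greater than $2^{s-1}$ in all $\tau$ preceding repetitions. While its load is that large, each repetition removes it with probability at least $1-e^{-1/2}>1/3$. By the choice of $\tau$, the expected volume removed by Step 2 during the round is at most $\eps dn$.

Every edge of $H$ separated in a repetition of Step 1 lies in $\partial_HA_v$ for some active $v$. Comparison with the empty set gives $|\partial_HA_v|\le\psi\vol(A_v)$. A vertex of load $\lambda\le2^s$ lies in $\lambda2^{-s}$ active sets in expectation, and is removed with probability at least $\lambda2^{-s}/2$. So the expected number of edges separated in the repetition is at most $2\psi$ times the expected volume removed. Altogether,
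\begin{equation}\label{eq:round}
\mathbb E[Y]\le2\psi(a_j-a_{j+1})+\eps dn.
\end{equation}

At the end of the round all loads are zero, so every $A_v$ is empty. For a cell $C$ and $v\in C$, the set $C\cap F$ is a candidate for $A_v$, by Corollary~\ref{cor:nbhd}. Hence $\psi\vol(C\cap F)\le|\partial_H(C\cap F)|$. An edge of $H$ that leaves $C\cap F$ either lies in $\partial C$, or goes to a vertex of $C$ removed in this round. Summing over cells gives
\[
\psi a_{j+1}\le30\eps dn+\mathbb E[Y].
\]
Together with \eqref{eq:round}, this yields
\[
a_{j+1}\le\frac23a_j+\frac{31\eps dn}{3\psi}=\frac23a_j+\frac16\Bigl(\frac56\Bigr)^jdn.
\]
By induction, $a_j\le(5/6)^jdn$. Now \eqref{eq:round} shows that each round cuts at most $125\eps dn$ edges in expectation. The vertices left after the last round have expected volume at most $\eps dn$. Since $j^*=O(\log(1/\eps))$, the theorem follows.
\end{proof}

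\end{document}
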